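\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newcommand{\M}{\mathcal M}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1:} }
\begin{document}

\centerline{\bf Shock Waves, Naked Singularities}
\centerline{and}
\centerline{\bf Non-Uniqueness for the Einstein--Euler Equations}
\vspace{.3cm}
\centerline{Claude. Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth initial data do not determine a unique entropy solution of the spherically symmetric Einstein--Euler equations. For every equation of state $p=\sigma\rho$, $0<\sigma<1$, and every $N$, we construct smooth, asymptotically flat data on ${\bf R}^3$ having at least $N$ geometrically different entropy solutions. These coincide until a naked singularity forms. The singularity is a single event, across which the conservation laws hold. Afterwards each solution again has a {\it regular center}, behind an outgoing wave. The wave is a Lax shock if $\sigma\le1/3$ and a $C^1$ sound front if $\sigma>1/3$. For suitable Lipschitz data we obtain a continuum of solutions without any shocks. We also show that for each $\sigma\le1/3$ there are infinitely many self-similar shock waves with a regular center that expand into the static singular isothermal sphere.
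\end{abstract}

\section{Introduction}

In classical general relativity, the Cauchy problem says nothing about the future of a naked singularity. For a perfect fluid this need not end the matter. Classical solutions of the Euler equations also break down at shock waves, and there one recovers predictability by passing to weak solutions and imposing an entropy condition. The spherically symmetric Einstein--Euler equations have such a theory of weak solutions, \cite{GT}. They also form naked singularities from smooth data, as was found numerically by Ori and Piran, \cite{OP}, and proved for small sound speed by Guo, Had\v zi\'c and Jang, \cite{GHJ}. This raises the question: {\it is an entropy solution with smooth initial data unique?} The question is sharpest when the singularity is not allowed to act as a source. We therefore require that it be confined to one event, that the conservation laws hold across this event, and that the center be regular afterwards. In this paper we show that even then the answer is no, for every equation of state $p=\sigma\rho$, $0<\sigma<1$.

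We know of no earlier theorem that decides this question. Carr and Gundlach, \cite{CG}, studied numerically the continuation of self-similar fluid solutions through a shock. For the critical solution of scalar field collapse, the computations in \cite{MG} indicate that a regular center does single out one continuation. The question of a selection criterion is raised for nonlinear wave equations in \cite{KK}. Without gravity, implosions are continued past the singular time in \cite{CCSV}, and non-uniqueness from smooth data is known by convex integration, \cite{CKMS}, a method whose solutions are neither symmetric nor piecewise smooth. The closest rigorous result concerns a problem going back to Cahill and Taub, \cite{CT}: to find a self-similar shock wave with a regular center that expands into the static singular isothermal sphere, with the same equation of state on both sides. Alexander, \cite{Al}, proved that one such wave exists when $\sigma=1/3$.

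Our conclusions are these. For every $\sigma$ and $N$ there are $C^\infty$, asymptotically flat data with at least $N$ entropy solutions (Theorem \ref{main}). Each is smooth except at one event and along one outgoing wave. They are distinguished by the invariant $\tau^2\rho$ at the center, where $\tau$ is the proper time since the singularity. There are also Lipschitz data that collapse to the static singular sphere itself, which can then wait for an arbitrary time before expanding again (Theorem \ref{main2}). The problem of Cahill and Taub has infinitely many solutions for each $\sigma\le1/3$ (Theorem \ref{explode}).

The method comes from the paper \cite{ST} of Smoller and Temple, who join an expanding Friedmann universe to an exterior of Tolman--Oppenheimer--Volkoff (TOV) type. They match the metrics first, so that the mass function is continuous and the jump conditions reduce to a single conservation constraint. What remains is an ODE with a degenerate rest point, which they control by invariant regions. In their problem the entropy condition selects exactly one solution. We keep this scheme, but we let the interior range over the self-similar solutions with a dense regular center, and we take for the exterior the flow left behind by a collapse. In a cross-section of phase space the interiors trace out a {\it spiral}, while the states that can be matched to the exterior trace out a {\it ray}. Every crossing is a solution.

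Oscillation about a singular steady state is a known source of multiplicity. It yields many expanders for the harmonic map flow, \cite{GR}. Sandine, \cite{Sa}, used it to construct smooth Newtonian implosions, and our Theorem \ref{implode} is a relativistic version of that idea; implosions of this kind were seen numerically in \cite{OP,EC}. Numerical evidence for infinitely many Newtonian isothermal shocks appears in \cite{BL}. Matching through weak discontinuities at a nodal sonic point is discussed in \cite{WS,OP}, and the sonic points are classified in \cite{Ha}.

In Section 2 we state the equations and define entropy solutions. In Section 3 we derive the self-similar system and match its solutions across shocks. In Section 4 we construct the spiral, and in Section 5 the rays. In Section 6 we assemble the spacetimes and make them asymptotically flat. Section 7 contains concluding remarks.

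\section{The Equations and the Static Singular Sphere}

We set Newton's constant and the speed of light equal to one, fix $0<\sigma<1$, and write
$$c=\sqrt\sigma,\qquad n=\frac{2\sigma}{1+\sigma},\qquad\omega_0=\frac{n}{1+\sigma}.$$
Thus $c$ is the speed of {\it sound}, $0<n<1$, and $n\le1/2$ if and only if $\sigma\le1/3$. In standard Schwarzschild coordinates the metric is
\begin{equation}
-a^2X^2dt^2+a^2dr^2+r^2d\Omega^2,\qquad a^{-2}=1-\frac{2m}{r}.
\end{equation}
Let $v=\tanh\theta$ be the fluid velocity measured by an observer at fixed $r$, and put
$$E=\rho\,\frac{1+\sigma v^2}{1-v^2},\qquad J=\rho\,\frac{(1+\sigma)v}{1-v^2},\qquad P=\rho\,\frac{\sigma+v^2}{1-v^2},$$
$$\mu=\frac{a^2m}{r},\qquad\omega=4\pi r^2a^2\rho,\qquad\Lambda=1+(1-\sigma)\omega-2\mu.$$
Note that $a^2=1+2\mu$. For Lipschitz metrics, the Einstein--Euler equations are weakly equivalent to the following system, \cite{GT}:
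\begin{gather}
m_r=4\pi r^2E,\qquad m_t=-4\pi r^2XJ,\label{m}\\
rX_r=(1-\Lambda)X,\label{X}\\
(r^2E)_t+(r^2XJ)_r=0,\label{en}\\
(r^2J)_t+(r^2XP)_r=rX\rho\{2\sigma(1-\omega)-(1-\sigma)\mu\}.\label{mo}
\end{gather}
The entropy condition says that $\rho^{1/(1+\sigma)}$ times the four-velocity has non-negative divergence:
\begin{equation}
\big(r^2a\rho^{\frac1{1+\sigma}}\cosh\theta\big)_t+\big(r^2aX\rho^{\frac1{1+\sigma}}\sinh\theta\big)_r\ge0.\label{ent}
\end{equation}

By an {\it entropy solution} on a strip $|t|\le t_0$, $r\ge0$, we mean functions $\rho>0,\theta,m,X$ with the following properties.
\begin{itemize}
\item The functions $r^2\rho,\theta,a,X$ are locally bounded up to $r=0$, and the right side of (\ref{mo}) is locally integrable up to $r=0$.
\item The mass $m$ is locally Lipschitz with $m(t,0)=0$, the coefficient $X$ is positive and locally Lipschitz in $r>0$, and (\ref{m}), (\ref{X}) hold almost everywhere.
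\item The relations (\ref{en})--(\ref{ent}) hold weakly, for test functions supported in $|t|<t_0$ that {\it need not vanish at $r=0$}.
\end{itemize}
All our solutions are continuous near $t=-t_0$, so they take their initial data classically. The center is {\it regular} at a given time if $\rho$, $v/r$, $m/r^3$ and $\ln X$ are smooth functions of $(t,r^2)$ near it.

The {\it static singular sphere} is the TOV solution
\begin{equation}
v=0,\quad\mu=\omega=\omega_0,\quad X=\frac{r^n}{1-n},\quad\rho=\rho_0(r)=\frac{\omega_0}{4\pi(1+2\omega_0)r^2}.\label{static}
\end{equation}
On it $\Lambda=1-n$. We measure deviations from it by
$$\chi=\frac{1}{1+\sigma}\ln\frac{\rho}{\rho_0(r)},\qquad R_\pm=c\chi\pm\theta.$$
Let $D=r\partial_r$ and $T=(r/X)\partial_t$. Given (\ref{X}), the combinations $\cosh\theta\cdot(\ref{en})-\sinh\theta\cdot(\ref{mo})$ and $\cosh\theta\cdot(\ref{mo})-\sinh\theta\cdot(\ref{en})$ reduce to
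\begin{align*}
(T+vD)\chi+(vT+D)\theta&=-v(n+\mu-\omega),\\
\sigma(vT+D)\chi+(T+vD)\theta&=n-\mu-\sigma\omega.
\end{align*}
The first of these is the conservation of entropy, so Lipschitz solutions of (\ref{m})--(\ref{mo}) satisfy (\ref{ent}) with equality. In characteristic form the pair reads
\begin{gather}
\{(1\pm cv)T+(v\pm c)D\}R_\pm=\pm G_\pm,\label{char}\\
G_\pm=n-\mu-\sigma\omega\mp cv(n+\mu-\omega).\nonumber
\end{gather}

\section{Shock Matching of Self-Similar Solutions}

We look for solutions in which $\mu,\chi,\theta$ and $V=r/(\lambda tX)$ depend only on $z=t/r^\lambda$. The constant $\lambda>0$ reflects the choice of time coordinate and is fixed in Section 6. Here $V$ is the speed of the curves $z=const.$ relative to observers at fixed $r$, and
$$u=\frac{V-v}{1-vV}$$
is their speed relative to the fluid. On functions of $z$ we have $T=-VD$ and $D=d/ds$, where $s=const.-\lambda^{-1}\ln|z|$. Hence (\ref{m})--(\ref{mo}) are equivalent to the autonomous system
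\begin{equation}
\begin{gathered}
DV=\Lambda V,\qquad D\mu=(1+2\mu)\Big(\frac{\omega E}{\rho}-\mu\Big),\\
(1-vV)(c\mp u)DR_\pm=G_\pm,
\end{gathered}\label{ode}
\end{equation}
together with the algebraic relation, coming from the equation for $m_t$,
\begin{equation}
Q\equiv V\Big(4\pi r^2E-\frac mr\Big)-4\pi r^2J=0.\label{Q}
\end{equation}
Using $D(m/r)=4\pi r^2E-m/r$ and (\ref{en}), one finds $DQ=(\Lambda-1)Q$. So (\ref{Q}) defines an invariant three-dimensional manifold $\M$, which is our phase space.

Let $y=1/V$. Since (\ref{Q}) gives $m/r=4\pi r^2(E-yJ)$, we may use $(y,R_+,R_-)$ as coordinates on $\M$, and the solution (\ref{static}) is the {\it static line} $R_\pm=0$. Near this line $\Lambda\ne0$, and the equations become
\begin{equation}
\Lambda\{1\pm cv-y(v\pm c)\}\frac{dR_\pm}{dy}=\pm G_\pm.\label{y}
\end{equation}
This system is regular at $y=0$, which is the time $t=0$, and at the light cones $y=\pm1$. On the static line it is singular only at the sonic points $y=\pm1/c$. The equations are invariant under the {\it time reversal} $(y,\theta)\to(-y,-\theta)$.

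For small ${\bf R}\in{\bf R}^2$, the {\it outer orbit} $O_{\bf R}$ is the solution of (\ref{y}) with $(R_+,R_-)={\bf R}$ at $y=0$. As ${\bf R}\to0$ it converges to the static line, uniformly on compact subsets of $|y|<1/c$.

We now match two orbits across a curve $z=const.$ As in \cite{ST}, we first require the metric, that is $V$ and $\mu$, to be continuous. Then (\ref{Q}) already gives the jump condition $[J-VE]=0$, and only one conservation constraint remains. Its solution is the classical relativistic jump relation, cf.\ \cite{CT}.

\begin{Theorem}\label{jump}
Let an outer state in $\M$ have $0<V<1$ and $c<u_o<1$. Define an inner state with the same $V$ and $\mu$ by
\begin{equation}
u_i=\frac{\sigma}{u_o},\qquad\frac{\rho_iu_i}{1-u_i^2}=\frac{\rho_ou_o}{1-u_o^2}.\label{RH}
\end{equation}
Then the inner state lies in $\M$, and the two states are joined by an outgoing Lax shock across which (\ref{en})--(\ref{ent}) hold.
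\end{Theorem}

\pf{Proof} In the rest frame of the interface, the fluxes of energy and momentum are $-(1+\sigma)\rho u/(1-u^2)$ and $\rho(\sigma+u^2)/(1-u^2)$. The first is continuous by (\ref{RH}). Their ratio is a multiple of $u+\sigma/u$, so the second is continuous too. Boosting back gives $[J-VE]=[P-VJ]=0$. These are the jump conditions for (\ref{en}), (\ref{mo}), and the first shows that the inner state satisfies (\ref{Q}). The Lax inequalities are $0<u_i<c<u_o$.

The fluid crosses from the outer to the inner side. By (\ref{RH}), its entropy flux $\rho^{1/(1+\sigma)}u/\sqrt{1-u^2}$ is the same multiple of $e^{H(u)/(1+\sigma)}$ on both sides, where $H(u)=\sigma\ln u+\frac{1-\sigma}2\ln(1-u^2)$. For $c<u<1$,
$$u\frac{d}{du}\{H(\sigma/u)-H(u)\}=\frac{(1+\sigma)(u^2-\sigma)^2}{(1-u^2)(u^2-\sigma^2)}>0.$$
The bracket vanishes at $u=c$, so $H(u_i)>H(u_o)$. This is (\ref{ent}). $\Box$

\section{The Solutions With a Regular Center}

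Consider a continuous curve $K:(0,\epsilon_0]\to{\bf R}^2\setminus\{0\}$ with $K(\epsilon)\to0$ as $\epsilon\to0$. We call $K$ a {\it ray} if a continuous choice of its polar angle is bounded, and a {\it spiral} if this angle tends to $+\infty$ or to $-\infty$. A local diffeomorphism fixing $0$ changes the angle, up to sign, by a bounded amount. It therefore preserves both notions.

\begin{Theorem}\label{spiral}
For small $\ell>0$ there is an orbit $\Gamma_\ell$ in $\M$ on which $Ve^{-s}$, $ve^{-s}$, $\omega e^{-2s}$ and $\mu e^{-2s}$ are analytic functions of $e^{2s}$ near $s=-\infty$, with
$$Ve^{-s}\to\ell,\qquad\omega e^{-2s}\to1.$$
Let $\Sigma\subset\M$ be a surface transversal to the static line at a point with $0<V<c$, with coordinates centered at that point. For small $\ell$ the orbit $\Gamma_\ell$ reaches $\Sigma$ while remaining in $|u|<c$, and the points of arrival form a spiral $\Gamma$.
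\end{Theorem}

We call the $\Gamma_\ell$ {\it regular orbits}. The proof uses the classical lemma of Briot and Bouquet, in a form with a parameter.

\begin{Lemma}\label{BB}
Let $f(\xi,Z)$ and $Z_0(b)$ be analytic, with $f(0,Z_0(b))=0$. Assume that no eigenvalue of $L=f_Z(0,Z_0(0))$ is a positive integer. Then $\xi Z'=f(\xi,Z)$ has a solution $Z(\xi,b)$, analytic near $(0,0)$, with $Z(0,b)=Z_0(b)$. For each small $b$ it is the only analytic solution with this initial value.
\end{Lemma}

\pf{Proof} Rescale $\xi$ and consider the equation $\xi W'-f(\delta\xi,Z_0(b)+W)=0$ for a series $W=\sum_{j\ge1}W_j\xi^j$. The left side is an analytic map from the series with $\sum j|W_j|<\infty$ to those with $\sum|W_j|<\infty$. At $W=0$, $\delta=b=0$, it vanishes, and its derivative $W_j\mapsto(j-L)W_j$ is invertible. The analytic implicit function theorem gives the solution. The coefficients are determined recursively, so it is unique. $\Box$

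\pf{Proof of Theorem \ref{spiral}} We first extend the flow to $V=0$. With $v=Vw$ and $\kappa=\mu/\omega$, relation (\ref{Q}) reads
$$(1+\sigma)w(1-V^2w)=(1-\kappa)(1-V^2w^2).$$
Near $V=0$ this determines $w$ as an analytic function of $(V^2,\kappa)$, so $(V,\omega,\kappa)$ are coordinates on $\M$. By (\ref{ode}),
\begin{align*}
D\chi&=\frac{n-\mu-\sigma\omega-uv(n+\mu-\omega)}{(1-vV)(\sigma-u^2)},\\
D\ln\omega&=2\Big(\frac{\omega E}{\rho}-\mu\Big)+(1+\sigma)D\chi,\\
D\kappa&=(1+2\mu)\Big(\frac E\rho-\kappa\Big)-\kappa\,D\ln\omega.
\end{align*}
The right sides are analytic in $(V^2,\omega,\kappa)$ near $V=0$. At $V=\omega=0$ we have $\Lambda=1$, $D\ln\omega=2$ and $D\kappa=1-3\kappa$. Apply Lemma \ref{BB} with $\xi=e^{2s}$, $Z=(Ve^{-s},\omega e^{-2s},\kappa)$ and $Z_0=(\ell,1,1/3)$. The eigenvalues are $0,0,-3/2$. We obtain orbits $\Gamma_\ell$ with the stated expansions, depending continuously on $\ell\ge0$.

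The orbit $\Gamma_0$ lies in the invariant plane $V=0$, where the equations are the TOV equations
\begin{equation}
D\mu=(1+2\mu)(\omega-\mu),\qquad D\omega=\omega\Big\{2+(1-\sigma)\omega-\Big(3+\frac1\sigma\Big)\mu\Big\}.\label{TOV}
\end{equation}
It converges to $(\omega_0,\omega_0)$. This is known, cf.\ \cite{Ma}, and we include the argument. Put $\eta=2m/r$, $\gamma=(1+\sigma)/2$ and $e^Y=8\pi r^2\rho\,(1-\eta)^{-\gamma}$. Then
$$D\eta=(1-\eta)^\gamma(e^Y-\phi(\eta)),\qquad DY=f(\eta),$$
where $\phi=\eta(1-\eta)^{-\gamma}$ is increasing, and $f=2-\eta/(\omega_0(1-\eta))$ is decreasing with a zero $\eta_0\in(0,1)$. The function
$$\mathcal L=e^Y-\phi(\eta_0)Y-\int_{\eta_0}^\eta f(\xi)(1-\xi)^{-\gamma}d\xi$$
has compact sublevel sets in $\{0\le\eta<1\}$, and $D\mathcal L=f(\eta)(\phi(\eta)-\phi(\eta_0))\le0$. Also $D\eta>0$ on $\eta=0$. The only invariant subset of $\eta=\eta_0$ is the rest point, so convergence follows from LaSalle's principle.

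The linearization of (\ref{TOV}) at $(\omega_0,\omega_0)$ has trace $-(1+n)$ and determinant $2(1+2\omega_0)$. As $(1+n)^2<4$, the rest point is a stable focus. Choose a complex coordinate $\zeta$, real-linear in $(\mu-\omega_0,\omega-\omega_0)$, in which the linearization is multiplication by $\nu$, with ${\rm Re}\,\nu<0<{\rm Im}\,\nu$. The static line $\zeta=0$ is invariant, so for the full system
$$D\zeta=\nu\zeta+O\big((V+|\zeta|)|\zeta|\big).$$
Hence in a small cylinder $|\zeta|\le\delta$, $0<V\le\delta$, we have
\begin{equation}
D\ln|\zeta|\le\tfrac12{\rm Re}\,\nu,\qquad D\arg\zeta\ge\tfrac12{\rm Im}\,\nu,\qquad\tfrac12(1-n)\le D\ln V\le2.\label{cyl}
\end{equation}
Fix $s_1$ with $0<|\zeta(s_1)|<\delta$ on $\Gamma_0$. As $\ell\to0$ we have $\Gamma_\ell(s_1)\to\Gamma_0(s_1)$, and $V>0$ on $\Gamma_\ell$. By (\ref{cyl}), $\Gamma_\ell$ leaves the cylinder through $V=\delta$, at a time that is continuous in $\ell$ and tends to infinity. At that time $|\zeta|\to0$ and $\arg\zeta\to\infty$, so the exit points form a spiral. The flow is regular along the static line between $V=\delta$ and $\Sigma$, and it carries this spiral to $\Sigma$ by a local diffeomorphism. $\Box$

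\medskip
We shall use the spiral only through the following lemma.

\begin{Lemma}\label{cross}
A ray $K$ meets a spiral $\Gamma$ in points arbitrarily close to $0$. For every $N$ there is an $\epsilon_1>0$ such that every continuous curve sufficiently close to $K$, uniformly on $[\epsilon_1,\epsilon_0]$, meets $\Gamma$ in at least $N$ different points.
\end{Lemma}

\pf{Proof} Lift to the half plane of polar coordinates $(\varrho,\vartheta)$, and suppose $|\vartheta|<M$ on $K$. Let $0<\varrho_0<|K(\epsilon_0)|$. For a suitable integer $j$, a compact arc of the lift of $\Gamma$ crosses the strip $|\vartheta-2\pi j|\le M$ from side to side, within $\varrho<\varrho_0$. This arc lies in $\varrho>\varrho_1$ for some $\varrho_1>0$. A compact arc of a lift of $K$ runs through the interior of the same strip, from $\varrho>\varrho_0$ to $\varrho<\varrho_1$. So does every curve uniformly close to it. Two paths that cross a rectangle between different pairs of opposite sides must meet, and we get an intersection with $\varrho_1<\varrho<\varrho_0$. Now repeat with $\varrho_1$ in place of $\varrho_0$. $\Box$

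\section{Explosions and Implosions}

In this section we connect the regular orbits to the outer orbits.

\begin{Theorem}\label{explode}
(i) For every $N$ there is a $\delta_N>0$ such that, if $|{\bf R}|<\delta_N$, then $O_{\bf R}$, followed into $y>0$, can be joined to $\Gamma_\ell$ for at least $N$ values of $\ell$. The junction is a Lax shock if $\sigma\le1/3$. If $\sigma>1/3$, it lies at a sonic point and the joined path is $C^1$ in $s$. In particular, for ${\bf R}=0$ there are infinitely many such $\ell$.

(ii) For every $\sigma$, infinitely many regular orbits can be joined to $O_0$ at the sonic point $V=c$ so that the joined path is Lipschitz in $s$.
\end{Theorem}

\begin{Theorem}\label{implode}
There are ${\bf R}_j\to0$ such that $O_{{\bf R}_j}$, followed into $y<0$, continues analytically through a sonic point to the time reversal of a regular orbit.
\end{Theorem}

\subsection{The equations near the sonic point}

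We linearize about the static line. Relation (\ref{Q}) gives $\delta\mu=\delta\omega-n\theta/V$. Together with $\omega=\omega_0e^{(1+\sigma)\chi}(1+2\mu)/(1+2\omega_0)$, this gives $\delta\omega=n(1+2\omega_0)\chi-2n\omega_0\theta/V$. Therefore
\begin{equation}
G_\pm=-n(1+2n+\sigma)\chi+n\Big(\frac{1+2n}{V}\mp c\Big)\theta+O(\chi^2+\theta^2).\label{Glin}
\end{equation}
Define
$$x=c-u,\qquad g=\frac{G_+}{1-vV},\qquad h=\frac{G_-}{(1-vV)(c+u)},\qquad R=R_-,\qquad q=\frac gx.$$
Thus $DR_+=q$ and $DR=h$. At the sonic point $V=c$, $R_\pm=0$, to first order,
\begin{equation}
x=c-V+(1-\sigma)\theta,\qquad g=-cnR_+-\frac{n(1+2n)}{c}R_-.\label{lin}
\end{equation}
So $(x,g,R)$ are analytic coordinates on $\M$ centered at this point. The static line is $g=R=0$, and the subsonic side is $x>0$. In the coordinates $(V,R_+,R_-)$ we have $D=D_0+q\,\partial_{R_+}$, where $D_0=\Lambda V\partial_V+h\,\partial_{R_-}$ is analytic. Hence
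\begin{equation}
Dx=A_1+A_2q,\qquad Dg=B_1+B_2q,\qquad DR=h,\label{son}
\end{equation}
where $A_1=D_0x$, $A_2=\partial_{R_+}x$, $B_1=D_0g$ and $B_2=\partial_{R_+}g$ are analytic in $(x,g,R)$. Both $B_1$ and $h$ vanish on the static line, and at the origin
\begin{equation}
A_1=-c(1-n),\qquad A_2=\frac{1-\sigma}{2},\qquad B_2=-cn,\qquad\partial_RB_1\ne0.\label{coef}
\end{equation}
The first three values follow from (\ref{lin}). For the last, work to first order in $R$ along the axis $x=g=0$. There (\ref{lin}) gives $\theta=-(1+2n+\sigma)R/(2\sigma)$, and (\ref{Glin}) gives $h=n\theta$ and $\partial_Vg=-n(1+2n)\theta/\sigma$. Thus
$$B_1=c(1-n)\,\partial_Vg+h\,\partial_{R_-}g=-\frac{n(1+2n)}{c}\,\theta,$$
which is a non-zero multiple of $R$. We also record that (\ref{son}) implies
\begin{equation}
xDq=B_1+(B_2-A_1)q-A_2q^2.\label{q}
\end{equation}

Let $\Sigma$ be the plane $x=x_1$, with coordinates $(g,R)$. The number $x_1>0$ is small and depends only on $\sigma$. The following lemmas provide three rays in $\Sigma$.

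\begin{Lemma}\label{LS}
Let $\sigma\le1/3$. For small $\epsilon>0$, apply Theorem \ref{jump} to the static state with $V=c+\epsilon$. The orbit through the inner state, followed inward, stays in $x>0$ and crosses $\Sigma$ transversally at a point $K_S(\epsilon)$. The curve $K_S$ is a ray.
\end{Lemma}

\begin{Lemma}\label{LF}
For every $\sigma$ there is a ray $K_F$ whose orbits, followed outward, join $O_0$ at the sonic point in a Lipschitz path. If $\sigma>1/3$ and ${\bf R}$ is small, there is a continuous curve $K_F^{\bf R}$ in $\Sigma$ whose orbits join $O_{\bf R}$ at a sonic point in a $C^1$ path, and $K_F^{\bf R}\to K_F$ uniformly as ${\bf R}\to0$.
\end{Lemma}

\begin{Lemma}\label{LA}
For every $\sigma$ there is a family of analytic orbits $\gamma_b$, defined on $|x|\le x_1$ and depending analytically on small $b$, with $\gamma_0$ the static line. Their points $K_A(b)$ on $\Sigma$, for $b>0$, form a ray.
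\end{Lemma}

We deduce the two theorems first, and then prove the lemmas.

\pf{Proof of Theorem \ref{explode}} Let $\sigma\le1/3$. Given $N$, choose $\epsilon_1$ by Lemma \ref{cross} for the ray $K_S$ and the spiral $\Gamma$. For $\epsilon_1\le\epsilon\le\epsilon_0$, take the state of $O_{\bf R}$ at $V=c+\epsilon$. For small ${\bf R}$ it exists, has $u>c$, and is uniformly close to the static state. Apply Theorem \ref{jump} and follow the inner state to $\Sigma$. For ${\bf R}=0$ these arcs fill a compact subset of $x>0$, where the flow is regular. So the resulting curve in $\Sigma$ converges uniformly to $K_S$ on $[\epsilon_1,\epsilon_0]$ as ${\bf R}\to0$. For small ${\bf R}$ it meets $\Gamma$ in $N$ different points, which belong to $N$ different values of $\ell$. This proves (i) when $\sigma\le1/3$. When $\sigma>1/3$, apply Lemma \ref{cross} to $K_F$ and $K_F^{\bf R}$. For (ii), apply it to $K_F$ alone. $\Box$

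\pf{Proof of Theorem \ref{implode}} By Lemma \ref{cross} there are $b_j\to0$ with $K_A(b_j)\in\Gamma$. Then $\gamma_{b_j}$ is the analytic continuation of a regular orbit. At $x=-x_1$ it is supersonic, and it converges to the static line as $j\to\infty$. By continuous dependence in (\ref{y}), for large $j$ it extends to $y=0$, where $R_\pm\to0$. Now reverse time. $\Box$

\subsection{The shock waves}

\noindent{\bf Proof of Lemma \ref{LS}:} We have $u_o=c+\epsilon$ and $u_i=c-\epsilon+O(\epsilon^2)$. By (\ref{RH}) and $\theta={\rm artanh}\,V-{\rm artanh}\,u$, the inner state has
$$x=\epsilon+O(\epsilon^2),\qquad\theta=\frac{2\epsilon}{1-\sigma}+O(\epsilon^2),\qquad c\chi=\frac{2\epsilon}{1-\sigma}+O(\epsilon^2).$$
So $R=O(\epsilon^2)$, and by (\ref{lin}), $q\to-q_*$ with $q_*=4cn/(1-\sigma)$. For small $\epsilon$ the inner state therefore lies in the region
$$\mathcal R=\{0<x\le x_1,\ \ -2q_*<q<0,\ \ |R|<|g|\},$$
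with $|q|\le\frac32q_*$. We show that its orbit can leave $\mathcal R$ only through $x=x_1$.

In $\mathcal R$, the coefficients $A_1,A_2,B_2$ differ from their values (\ref{coef}) by $O(x)$, while $B_1$ and $h$ are $O(|g|)=O(x|q|)$. Thus $Dx$ is negative and bounded away from zero, and we can take $x$ as the independent variable. From (\ref{son}),
\begin{equation}
x\frac{d\ln|g|}{dx}=\Psi(|q|)+O(x),\qquad\Big|\frac{dR}{dx}\Big|\le Cx|q|,\label{Psi}
\end{equation}
where
$$\Psi(\xi)=\frac{cn}{c(1-n)+\frac12(1-\sigma)\xi}.$$
If $x_1$ is small, then $d|g|/dx\ge\frac12\Psi(2q_*)|q|>|dR/dx|$. So the inequalities $g<0$ and $|R|<|g|$ persist. Since $n\le1/2$, the decreasing function $\Psi$ satisfies $\Psi(\xi)<1$ for $\xi>0$. By (\ref{Psi}),
\begin{equation}
x\frac{d\ln|q|}{dx}\le\Psi(|q|)-1+Cx.\label{dec}
\end{equation}
Hence $|q|e^{-Cx}$ decreases, and $|q|<2q_*$ persists provided $e^{Cx_1}<4/3$. So the orbit reaches $\Sigma$ at a point of the sector $|R|<-g$, which depends continuously on $\epsilon$.

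It remains to show that $q(x_1)\to0$ as $\epsilon\to0$. If $|q(x_1)|\ge\delta$, then $|q|\ge\frac34\delta$ on the whole arc. Integrating (\ref{dec}) from $x=\epsilon+O(\epsilon^2)$ then gives
$$\ln\delta\le C'-\big(1-\Psi(\tfrac34\delta)\big)\ln(x_1/\epsilon),$$
which is false for small $\epsilon$. $\Box$

\subsection{The sound fronts}

\noindent{\bf Proof of Lemma \ref{LF}:} Let a dot denote the operator $xD$. Then (\ref{son}) becomes the analytic system
\begin{equation}
\dot x=A_1x+A_2g,\qquad\dot g=B_1x+B_2g,\qquad\dot R=hx.\label{des}
\end{equation}
The new time runs outward in $x>0$ and inward in $x<0$. The $R$-axis consists of rest points. At the origin the remaining eigenvalues are $-c(1-n)$ and $-cn$, with invariant plane $R=0$.

By the stable manifold theorem for a normally attracting curve of rest points, \cite{Fe}, a neighborhood of the origin is foliated by invariant surfaces $R=\Theta(x,g,I)$, with $\Theta$ of class $C^1$. Orbits that start near the origin stay near it, and those on the leaf $I$ converge exponentially to $(0,0,I)$. In particular $s$, which satisfies $\dot s=x$, has a finite limit along each orbit. The static line lies in the leaf $I=0$, so $\Theta(x,0,0)=0$. Define
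$$K_F(g)=(g,\Theta(x_1,g,0)),\qquad0<g\le g_0,$$
with $g_0$ small. This curve lies in a half plane and tends to $0$, so it is a ray.

On the leaf $I=0$, the set $g=0$ is the invariant static line. Hence $g>0$ along the orbit through $K_F(g)$. Since $\dot x=A_2g>0$ where $x=0$, we also have $x>0$ along it. By (\ref{q}), $\dot q<0$ when $q$ is large, so $q$ is bounded. Thus $DV$, $DR_+=q$ and $DR_-=h$ are bounded, and the orbit reaches the sonic point at a finite value of $s$. Continuing it by the supersonic part of the static line gives a Lipschitz path.

Now let $\sigma>1/3$, so that $B_2-A_1=-c(2n-1)<0$ at the origin. Fix a small $\delta>0$, and then a small neighborhood of the origin. Regard the right side of (\ref{q}) as a polynomial in $q$. For coefficients taken in this neighborhood, it is positive at $q=-\delta$, negative at $q=\delta$, and has derivative at most $-\frac12c(2n-1)$ in between. Consequently, on {\it either} side of $x=0$, an orbit that starts with $|q|\le\delta$ keeps this bound. It also keeps the sign of $x$, because $\dot x=x(A_1+A_2q)$. The coefficients converge to their values at $(0,0,I)$, so $q$ converges to the only zero in $[-\delta,\delta]$ of the limiting polynomial. This limit depends only on $I$. Two such orbits on the same leaf, one on each side of $x=0$, therefore join to form a $C^1$ path.

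For small ${\bf R}$, the outer orbit $O_{\bf R}$ crosses $x=-x_1$ near the static line. There it has $|q|\le\delta$, and it lies on a leaf $I({\bf R})$, with $I({\bf R})\to0$ as ${\bf R}\to0$. Take $g_0\le\delta x_1$ and $K_F^{\bf R}(g)=(g,\Theta(x_1,g,I({\bf R})))$. $\Box$

\subsection{The analytic crossings}

\noindent{\bf Proof of Lemma \ref{LA}:} For small $q$ we have $Dx\ne0$. With $g=xq$ and a prime for $d/dx$, equations (\ref{son}), (\ref{q}) become
\begin{equation}
xq'=F(x,q,R)\equiv\frac{B_1+(B_2-A_1)q-A_2q^2}{A_1+A_2q},\qquad xR'=\frac{xh}{A_1+A_2q}.\label{Fuchs}
\end{equation}
The right sides are analytic and vanish when $q=R=0$. By (\ref{coef}), at the origin
$$F_R\ne0,\qquad F_q=k\equiv\frac{n}{1-n}-1.$$

Suppose first that $k$ is not a positive integer. This includes $\sigma=1/3$, where $k=0$. Solve $F(0,b,R)=0$ for $R=R_0(b)$, with $R_0(0)=0$. Then apply Lemma \ref{BB} with $Z_0=(b,R_0(b))$. The eigenvalues are $k$ and $0$.

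If $k$ is a positive integer, substitute $q=x^k\hat q$ and $R=x^k\hat R$ in (\ref{Fuchs}). The resulting system for $(x\hat q',x\hat R')$ is analytic, and at $x=0$ its right side is $(F_R\hat R,-k\hat R)$. Apply Lemma \ref{BB} with $Z_0=(b,0)$. The eigenvalues are $0$ and $-k$.

In both cases we obtain an analytic family $\gamma_b$ on $|x|\le x_1$, if $x_1$ is small. It is analytic in $s$ as well, since $Dx\ne0$. The orbit $\gamma_b$ is the static line exactly when $b=0$. By uniqueness for (\ref{Fuchs}) in $x>0$, it follows that $K_A(b)\ne0$ for $b\ne0$. Being analytic, $K_A(b)=b^j(K_*+O(b))$ for some $j\ge1$ and $K_*\ne0$. Hence $K_A$ is a ray. $\Box$

\section{Non-Uniqueness Beyond the Singularity}

We can now state and prove the main results.

\begin{Theorem}\label{main}
Let $0<\sigma<1$ and $N\ge2$. There are $t_0>0$ and $C^\infty$ spherically symmetric, asymptotically flat data on ${\bf R}^3$ at $t=-t_0$, with finite mass and $\rho>0$, that have $N$ entropy solutions on $|t|\le t_0$ with the following properties.
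\begin{enumerate}
\item[(a)] They coincide for $t\le0$, and for $r\ge1$. They satisfy $\sup2m/r<1$.
\item[(b)] The center is regular for all $t\ne0$, and $\rho(t,0)\to\infty$ as $t\to0$.
\item[(c)] Each is smooth except at $(t,r)=(0,0)$ and on one timelike curve issuing from this point. The curve is a Lax shock if $\sigma\le1/3$. If $\sigma>1/3$, the solution is $C^1$ across it.
\item[(d)] Let $\tau$ be the proper time along the center, measured from $t=0$. For $t>0$, the quantity $\tau^2\rho(t,0)$ is a constant, and it is different for each solution. In particular, no two of the solutions are isometric.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{main2}
Let $0<\sigma<1$. There are spherically symmetric, asymptotically flat data on ${\bf R}^3$ at some time $t=-t_0<0$, with $\rho$ and $v$ Lipschitz and smooth except on one sphere, having the following property. For every $t_1\in[0,t_0)$ there are infinitely many entropy solutions on $|t|\le t_0$ whose center is singular exactly for $0\le t\le t_1$. Away from this singular set they are locally Lipschitz, and $C^1$ if $\sigma>1/3$. They satisfy (\ref{ent}) with equality.
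\end{Theorem}

By a {\it profile} we mean a path in $\M$ consisting of the time reversal of a regular orbit, an outer orbit $O_{\bf R}$, and a regular orbit $\Gamma_\ell$. The second junction is as in Theorem \ref{explode}. The first is as in Theorem \ref{implode}, or is the time reversal of a junction without a shock from Theorem \ref{explode}. Let $\lambda$ be the value of $\Lambda$ at $y=0$. We take ${\bf R}$ so small that $0<\lambda<1$.

\begin{Lemma}\label{LP}
A profile defines an entropy solution on ${\bf R}\times[0,\infty)$ with $\sup2m/r<1$. Its center is regular for $t\ne0$, and $4\pi\tau^2\rho(t,0)=\ell^{-2}$ for $t>0$.
\end{Lemma}

\begin{Lemma}\label{LT}
Let $U^*$ be the solution defined by a profile, and let $t_*$ be so small that the region $\{|t|\le t_*,\ r\ge1\}$ corresponds to a regular part of the outer orbit. For small $t_0$ there is a smooth solution $U$ of (\ref{m})--(\ref{mo}) on $\{|t|\le t_0,\ r\ge1\}$ that equals $U^*$ for $r\le3/2$. It depends only on the values of $U^*$ in $r\ge1$. The functions $m$, $\theta$, $\ln X$ and $\ln(r^4\rho)$ are bounded, and $\sup2m/r<1$. At $t=-t_0$ and for $r\ge3$, we have $v=0$ and $\rho=\varepsilon r^{-4}$ for a constant $\varepsilon>0$.
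\end{Lemma}

\noindent{\bf Proof of Theorem \ref{main}:} By Theorem \ref{implode}, choose $j$ with $|{\bf R}_j|<\delta_N$. By Theorem \ref{explode}(i), this implosion can be completed to a profile in $N$ ways, with $N$ different values of $\ell$. The profiles coincide for $y\le1$, because the junctions have $V<1$. By Lemma \ref{LP} they define $N$ entropy solutions. These coincide for $t\le0$, and on $\{|t|\le t_*,\ r\ge1\}$ when $t_*$ is small. In $r\ge1$, replace each of them by the one solution $U$ of Lemma \ref{LT}. The data at $t=-t_0$ are smooth, since the implosion is analytic. Properties (a)--(d) follow from the two lemmas. $\Box$

\pf{Proof of Theorem \ref{main2}} Take ${\bf R}=0$, so that $\lambda=1-n$. Use Theorem \ref{explode}(ii), or part (i) if $\sigma>1/3$. We obtain infinitely many solutions $U_\ell(t,r)$, $t\ge0$, without shocks, which equal (\ref{static}) outside the sound cone $z=1/c$. For $t\le0$ take the time reversal of one of them. For $0\le t\le t_1$ take (\ref{static}). For $t\ge t_1$ take any $U_\ell(t-t_1,r)$. In $r>0$ these pieces agree with (\ref{static}) near $t=0$ and $t=t_1$. Each piece satisfies the bounds (\ref{bd}) below, so the proof of Lemma \ref{LP} shows that together they form an entropy solution. For small $t_0$, all of these solutions equal (\ref{static}) in $r\ge1$, and we apply Lemma \ref{LT}. $\Box$

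\medskip
Different values of $t_1$ give geometrically different solutions. Indeed, $r$ is the area radius, and the slices $t=const.$ are orthogonal to the curves $r=const.$ So the proper time along $r=1$, from the initial slice to the last singular slice, is an invariant, and it increases with $t_1$. It remains to prove the two lemmas.

\pf{Proof of Lemma \ref{LP}} Parametrize the profile by $z$, where $D\ln|z|=-\lambda$ and $z/y\to1$ as $y\to0$. Near $y=0$ we have $d\ln|z|/d\ln|y|=\lambda/\Lambda$, so $z/y$ is analytic there. Since $s\to-\infty$ at both ends of the profile, $z$ ranges over ${\bf R}$. Put
$$z=\frac{t}{r^\lambda},\qquad X=\frac{r^{1-\lambda}}{\lambda}\,\frac yz.$$
Then $X>0$ and $V=r/(\lambda tX)$. By Section 3, we have a solution of (\ref{m})--(\ref{ent}) in $r>0$ with a locally Lipschitz metric. At $t=0$ it is smooth, so the equations hold there by continuity. The functions $\mu,\omega,\theta$ are bounded on the profile. In particular $\sup2m/r<1$.

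For $t>0$ we have $e^s=Cr\,t^{-1/\lambda}$ with a constant $C$, and similarly for $t<0$. The expansions in Theorem \ref{spiral} then show that the center is regular. For $t>0$ they give
$$X(t,0)=\frac{t^{1/\lambda-1}}{\lambda C\ell},\qquad\tau=\frac{t^{1/\lambda}}{C\ell},\qquad4\pi\rho(t,0)=\frac{C^2}{t^{2/\lambda}}.$$
Hence $4\pi\tau^2\rho(t,0)=\ell^{-2}$.

As $|z|\to\infty$, $|y|$ is comparable to $|z|^{1/\lambda}$, and $r^2\rho=O(y^{-2})$. Therefore
\begin{equation}
r^2\rho\le C,\qquad r^2X\rho\le Cr^{1-\lambda},\qquad X\le C\big(r^{1-\lambda}+|t|^{1/\lambda-1}\big).\label{bd}
\end{equation}
So $m$ is locally Lipschitz, with $m(t,0)=0$. The densities in (\ref{en})--(\ref{ent}) are locally bounded, and the source in (\ref{mo}) is $O(r^{-\lambda})$, which is integrable. The fluxes are $O(r^{1-\lambda}+r^n)$, locally uniformly in $t$. Multiply a test function by a cutoff that vanishes for $r<\delta$ and equals one for $r>2\delta$. The resulting error is $O(\delta^{1-\lambda}+\delta^n)$. Letting $\delta\to0$ gives (\ref{en})--(\ref{ent}) for test functions that do not vanish at $r=0$. $\Box$

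\pf{Proof of Lemma \ref{LT}} Let $0\le\varphi(r)\le1$ be smooth, equal to one for $r\le2$ and to zero for $r\ge3$. Choose $\varepsilon$ with $\varepsilon r^{-4}\le\rho^*$ on $\{|t|\le t_*,\ r\ge1\}$. At $t=-t_0$ put
$$\ln\rho=\varphi\ln\rho^*+(1-\varphi)\ln(\varepsilon r^{-4}),\qquad\theta=\varphi\,\theta^*,$$
and obtain $m$ by integrating $m_r=4\pi r^2E$ from the value of $m^*$ at $r=1$. Then $E\le E^*$. So $m\le m^*$, and $2m/r$ stays away from $1$.

Take as unknowns $W=(W_+,W_-,m)$, where $W_\pm=R_\pm+\frac{2c}{1+\sigma}\ln r$. The data for $W$ are bounded in each space $C^k_b([1,\infty))$, {\it uniformly as $t_0\to0$}. Define $X$ by
$$\ln X(t,r)=\ln X^*(t,1)+\int_1^r(1-\Lambda)\frac{dr}{r}.$$
The quantity $r(1-\Lambda)$ is a smooth function of $(1/r,W)$, up to $1/r=0$. Hence, on bounded sets where $2m/r$ stays away from $1$, the map $W\mapsto\ln X$ is bounded and Lipschitz from $C_b^k$ to $C_b^{k+1}$, for every $k\ge0$.

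Equations (\ref{char}) and $m_t=-4\pi r^2XJ$ form a diagonal hyperbolic system for $W$. Its speeds are $X(v\pm c)/(1\pm cv)$ and $0$, and its sources are $X$ times smooth functions of $(1/r,W)$. In view of the bound on $X$, the usual iteration along characteristics, \cite{CL}, applies: the iterates are bounded in $C^1_b$ and converge in $C^0_b$, and higher derivatives obey linear estimates. We obtain a smooth solution on a time interval whose length depends only on the $C^1_b$ norm of the data, on $\sup2m/r$, and on $U^*$. This length is independent of $t_0$, so it exceeds $2t_0$ when $t_0$ is small.

No boundary problem arises at $r=1$. The value $X(t,r)$ depends only on $W$ at smaller radii. So all iterates can be taken equal to $U^*$ on $1\le r\le2-C(t+t_0)$, where $C$ bounds $X^*$ on $1\le r\le2$. For small $t_0$ this region contains $1\le r\le3/2$.

Finally, (\ref{X}) holds by construction, and with (\ref{char}) it gives (\ref{en}) and (\ref{mo}). Then $\partial_t(m_r-4\pi r^2E)=0$, so the remaining equation in (\ref{m}) is propagated from the data. $\Box$

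\section{Concluding Remarks}

We have shown that spherical symmetry, the conservation laws, the entropy condition and regularity of the center together do not determine the evolution of a self-gravitating fluid from smooth data. The singularity in Theorem \ref{main} is naked in the local sense: there are no trapped spheres, and the outgoing light cone $y=1$ issues from it. All $N$ solutions are analytic across this cone near the singularity, and they agree for some distance beyond it. They separate only when the slower fluid wave arrives. For $\sigma>1/3$ they produce no entropy at all, so no rule based on the rate of entropy production can choose among them.

The value $\sigma=1/3$, which is distinguished in \cite{ST}, is distinguished here too. It is the value at which the two non-zero eigenvalues of (\ref{des}) cross. For $\sigma\le1/3$, the flow behind a weak shock relaxes to the static sphere, and this gives the infinite family of Theorem \ref{explode}. The shocks in that family become arbitrarily weak. For $\sigma>1/3$ we use sound fronts instead, and we do not decide whether shock waves with a regular center also exist in that range.

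Our data are special, and we make no claim about generic data or about null infinity. The results thus leave cosmic censorship open. They show that when a naked singularity does form, passing to entropy solutions need not restore predictability. It would be interesting to know whether a single $C^\infty$ datum can have infinitely many solutions, and whether a vanishing viscosity limit selects one of them.

\end{document}
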